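\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\eps{\varepsilon}
\newcommand\calA{\mathcal A}
\newcommand\calH{\mathcal H}
\newcommand\calQ{\mathcal Q}
\newcommand\calV{\mathcal V}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\curl{curl}

\title[Delocalisation and order on planar networks]{Delocalisation and order on planar networks: discrete Gaussian and XY models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the discrete Gaussian model at high temperature delocalises on every recurrent planar graph of bounded degree. Recurrence is therefore the exact criterion for delocalisation. No periodicity, unimodularity or growth condition is assumed.

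We also prove a converse to the Mermin--Wagner theorem: on a planar graph with faces of bounded degree, the XY model at low temperature is magnetised if and only if the graph is transient. In both results, the temperature threshold depends only on the degree bound.

The proofs start from the super-duality of two reflection percolations, as in the work of Glazman and Lammers. We replace the non-coexistence theorem by a finite-volume inequality that needs no symmetry: a crossing of each percolation can be traded for a vortex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

The Gaussian free field on an infinite graph has bounded variance exactly when the graph is transient. The spin-wave heuristic predicts that two non-Gaussian models inherit this criterion: integer-valued height functions at high temperature, and the XY model at low temperature. One implication is classical in each case. The discrete Gaussian model is localised on transient graphs, and the XY model has no magnetisation on recurrent graphs.

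The converse implications are harder, because topological defects have to be controlled. On $\Z^2$, the first is the theorem of Fr\"ohlich and Spencer~\cite{FS81}. Percolation proofs now cover all periodic planar graphs, but they pass through a non-coexistence theorem which relies on translation invariance. This article proves both converse implications for general planar graphs.

\subsection{Informal statement of the main results}

\subsubsection{Delocalisation on recurrent graphs}
Consider a planar graph of maximum degree $\Delta$, and the discrete Gaussian model at inverse temperature $\beta\le\kappa/\Delta$, where $\kappa$ is a universal constant. We show that the variance at a vertex diverges with the volume if and only if the graph is recurrent (Theorem~\ref{thm:dg}). For example, this applies to the dual of the uniform infinite planar triangulation, which is recurrent by~\cite{BS01}.

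\subsubsection{Order on transient graphs}
Consider a planar graph whose faces have degree at most $\Delta$, and the XY model at inverse temperature $\beta\ge\Delta/\kappa$. We show that the spontaneous magnetisation is nonzero if and only if the graph is transient (Theorem~\ref{thm:xy}). In particular, the model orders on every transient planar triangulation, however slowly it grows.

\subsection{Proof strategy}

\subsubsection{Super-duality}
Suppose that two vertices $x$ and $y$ usually have the same height, say zero. The reflections about the levels $-\frac12$ and $+\frac12$ give two percolations $\xi^+$ and $\xi^-$, and each must connect $x$ to $y$. The key idea of Glazman and Lammers~\cite{GL23} is to sample two such percolations jointly, so that each lies in the planar dual of the other. On cubic graphs this is achieved by half-integer heights on edges, a device due to Lammers~\cite{Lam22}.

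\subsubsection{Trading coexistence for a vortex}
Two disjoint crossings from $x$ to $y$ are not contradictory on a general graph. We instead reflect the heights along the side of each crossing. The two reflections compose to a shift by $2$, so we obtain a configuration with a vortex near $x$ and an antivortex near $y$. We prove that this map has bounded multiplicity (Theorem~\ref{thm:vortex}).

\subsubsection{Stiffening}
A monotone surgery turns any planar network into a cubic one. It also adds edges along a prescribed family of curves, which lets us use recurrence or transience. In the recurrent case, vortices become too expensive, and so the heights must fluctuate. In the transient case, the dual heights cannot fluctuate, and so vortices must be cheap. The latter is long-range order for the XY model.

\subsubsection{Doubling}
Our multiplicity bound depends on the degrees of $x$ and $y$, so $y$ cannot be a wired boundary. We glue the domain to its mirror image and let $y$ be the image of $x$. Correlation inequalities then take us back to zero boundary conditions.

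\subsection{Background}

\subsubsection{Height functions}
Sheffield~\cite{She05} introduced cluster swapping and non-coexistence into the study of delocalisation. Lammers~\cite{Lam22} treated periodic cubic planar graphs. Aizenman, Harel, Peled, and Shapiro~\cite{AHPS21} reached all periodic planar graphs for the discrete Gaussian model, by subdividing edges and merging vertices. Our reduction to cubic graphs is a weighted version of theirs. Dario, van Engelenburg, and Garban~\cite{DEG26} study disorder on periodic graphs. For trees, see~\cite{AB26,HS26}.

The closest result without symmetry is due to Glazman, Harel, and Zelesko~\cite{GHZ25}. On any planar graph, a tail-trivial, positively associated site percolation that is dominated by its complement has either zero or infinitely many infinite clusters. They exclude the second alternative on unimodular invariantly amenable graphs, and point to delocalisation on general graphs as a possible application. Our argument does not need uniqueness of infinite clusters.

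\subsubsection{The XY model}
Merkl and Wagner~\cite{MW94} proved the absence of order on recurrent graphs. The converse is false without a geometric assumption, already for trees~\cite{PS99}. Order is known under reflection positivity~\cite{FSS76}, and through random paths with exponential intersection tails~\cite{GS22}. To our knowledge, it was not known for all transient planar triangulations. Relations between level lines of the dual height function and spin correlations were developed in~\cite{AHPS21,EL23}.

\subsection{Organisation of the paper}
Section~\ref{sec:results} contains the formal statements. Section~\ref{sec:vortex} proves the vortex inequality, and Section~\ref{sec:stiff} describes the surgery. Sections~\ref{sec:dg} and~\ref{sec:xy} treat the two models.

\section{Definitions and formal statements}\label{sec:results}

A \emph{network} is a connected, locally finite multigraph with a conductance $c_e>0$ on each edge. Write $\pi(v)$ for the total conductance at $v$, with loops counted twice. An infinite network is \emph{planar} if it is embedded in the plane so that every compact set meets finitely many edges. Recurrence and transience refer to the random walk with the given conductances.

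\subsection{The discrete Gaussian model}

For a finite set of vertices $\Lambda$, let $\mu_\Lambda$ be the probability measure on integer-valued functions vanishing off $\Lambda$ given by
\[
\mu_\Lambda(h)\propto\exp\Big(-\tfrac12\sum_{e=uv}c_e\,(h(u)-h(v))^2\Big).
\]

\begin{theorem}[Delocalisation is equivalent to recurrence]\label{thm:dg}
There is a universal constant $\kappa>0$ with the following property. Let $G$ be an infinite planar network with $\pi(v)\le\kappa$ for all $v$, and let $o$ be a vertex. Then
\[
\lim_{\Lambda\nearrow G}\Var_{\mu_\Lambda}[h(o)]=\infty
\]
if and only if $G$ is recurrent.
\end{theorem}

\subsection{The XY model}

Here we write $J_e$ for the conductances. Let $\langle\,\cdot\,\rangle_\Lambda$ denote expectation for angles $\theta_v\in\mathbb R/2\pi\Z$ that vanish off $\Lambda$ and have density proportional to $\exp(\sum_{e=uv}J_e\cos(\theta_u-\theta_v))$.

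We use Ginibre's inequality~\cite{Gin70}: for every integer vector $q$, the correlation $\langle\cos(q\cdot\theta)\rangle$ is nonnegative, and is nondecreasing in each coupling. In particular, $m(v):=\lim_{\Lambda\nearrow G}\langle\cos\theta_v\rangle_\Lambda$ exists as a decreasing limit.

\begin{theorem}[Order is equivalent to transience]\label{thm:xy}
There is a universal constant $\kappa>0$ with the following property. Let $G$ be an infinite planar network whose faces are all bounded. Assume that the sum of $1/J_e$ along the boundary of each face is at most $\kappa$. Then $m(v)>0$ for some vertex $v$ if and only if $G$ is transient.
\end{theorem}

\begin{remark}
Some bound on $\pi$ is needed in Theorem~\ref{thm:dg}. Join $n-1$ to $n$ by $n$ parallel edges of conductance $\beta$, for each $n\ge1$. This network is recurrent. The height increments are independent and have summable variances, so the model is localised for every $\beta>0$.

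Our results are qualitative. We do not prove that the variance is comparable to the effective resistance.
\end{remark}

\subsection{The vortex inequality}

Consider a finite connected graph embedded in the sphere, with two distinguished vertices $x$ and $y$ called \emph{terminals}. A \emph{form} is an antisymmetric function on oriented edges. Its \emph{curl} at a face is its sum along the positively oriented boundary. The forms with zero curl are the gradients.

Give each edge an even summable \emph{weight} $w_e:\Z\to(0,\infty)$. For an integer function $q$ on the faces, set
\[
Z(q):=\sum_{\eta:\ \curl\eta=q}\ \prod_e w_e(\eta_e),
\]
where the sum is over integer-valued forms. Let $\P$ be the probability measure on integer-valued functions with $h(x)=0$ that is proportional to $\prod_e w_e(\nabla_eh)$.

\begin{definition}
A weight is \emph{flat} if it is nonincreasing on $\Z_{\ge0}$ and $w(0)+w(2)\le2w(1)$. The graph is \emph{admissible} if:
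\begin{itemize}
\item it has no loops, and no face is incident to both terminals;
\item every vertex other than $x$ and $y$ has degree at most three;
\item every neighbour of a terminal has degree two.
\end{itemize}
\end{definition}

Put $d:=\deg x+\deg y$. Let $\calQ$ be the set of integer functions $q$ on faces such that $q$ is supported on the faces incident to a terminal, $q$ sums to zero, its sum over the faces incident to $x$ is $\pm2$, and $\sum|q|\le2d+4$. Note that $|\calQ|\le(4d+9)^d$.

\begin{theorem}[Vortex inequality]\label{thm:vortex}
On an admissible graph with flat weights,
\[
\sum_{q\in\calQ}\frac{Z(q)}{Z(0)}\ \ge\ \frac{2\,\P(h(y)=0)-1}{d^2}.
\]
\end{theorem}

\section{The vortex inequality}\label{sec:vortex}

\subsection{Lipschitz representation}

Let $b(k)$ be the number of ways to write $k$ as an ordered sum of two elements of $\{\pm\frac12\}$. Any flat weight decomposes, with nonnegative coefficients, as
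\[
w=\big(w(0)-w(1)\big)\,b+\big(2w(1)-w(0)-w(2)\big)\,\mathbf 1_{[-1,1]}
+\sum_{K\ge2}\big(w(K)-w(K+1)\big)\,\mathbf 1_{[-K,K]}.
\]
Expand every weight in this way. In each term of the expansion, put a new vertex on every edge that receives $b$. This preserves admissibility, the faces, and $d$.

Each term is then a counting problem of the following kind. Every edge has a bound $K_e\in\{\frac12,1,2,\dots\}$. A form is \emph{Lipschitz} if $\eta_e\in\{-K_e,-K_e+1,\dots,K_e\}$ for all $e$. A \emph{height function} is a function $h$ with $h(x)=0$ and Lipschitz gradient. It takes values in $\frac12\Z$, so
\begin{equation}\label{eq:parity}
h(u)+h(v)\in K_{uv}+\Z\qquad\text{for every edge }uv.
\end{equation}

Let $\calH_j$ be the set of height functions with $h(y)=j$. Let $\calV$ be the set of Lipschitz forms with curl in $\calQ$.

\begin{proposition}\label{prop:count}
We have $d^2\,|\calV|\ge|\calH_0|-|\calH_1|-|\calH_{-1}|$.
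\end{proposition}

Summing over the terms of the expansion gives Theorem~\ref{thm:vortex}, since $\P(|h(y)|=1)\le1-\P(h(y)=0)$. The rest of this section proves the proposition.

\subsection{Graphical representation and super-duality}

For a height function $h$, define the edge sets
\[
\xi^+:=\{uv: h(u)+h(v)\ge K_{uv}\},\qquad
\xi^-:=\{uv: h(u)+h(v)\le-K_{uv}\}.
\]
The Lipschitz condition gives $h\ge0$ at both ends of an edge of $\xi^+$, and $h\le0$ at both ends of an edge of $\xi^-$. Since all bounds are strictly positive, we have the super-duality relation
\begin{equation}\label{eq:super}
\xi^+\cap\xi^-=\emptyset.
\end{equation}

An edge outside $\xi^+$ allows a reflection about $-\frac12$:
\begin{equation}\label{eq:reflect}
h(u)\ge0\ \text{ and }\ uv\notin\xi^+\quad\Longrightarrow\quad|h(u)+h(v)+1|\le K_{uv}.
\end{equation}
Indeed, $h(u)+h(v)\le K_{uv}-1$ by~\eqref{eq:parity}, and $h(u)+h(v)\ge2h(u)-K_{uv}\ge-K_{uv}$.

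\begin{lemma}\label{lem:arms}
At least $|\calH_0|-|\calH_1|-|\calH_{-1}|$ elements of $\calH_0$ have $x$ connected to $y$ both in $\xi^+$ and in $\xi^-$.
\end{lemma}

\begin{proof}
Let $h\in\calH_0$, and suppose that the $\xi^+$-cluster $C$ of $y$ does not contain $x$. Define $h'$ by replacing $h$ with $-1-h$ on $C$. By~\eqref{eq:reflect}, we have $h'\in\calH_{-1}$.

Consider the edges $uv$ with $h'(u)+h'(v)\le-K_{uv}-2$. They include the edges of $\xi^+$ in $C$. They include no edge from $u\in C$ to $v\notin C$, since there $h'(u)+h'(v)=h(v)-h(u)-1$. Hence $C$ is the cluster of $y$ for these edges, and $h\mapsto h'$ is injective. The same argument applied to $-h$ treats $\xi^-$.
\end{proof}

\subsection{Construction of the vortex}

All paths below are self-avoiding and run from $x$ to $y$. Two distinct paths with the same first edge separate at a vertex of degree three. Ordering them by which one turns right there gives a total order. Thus every nonempty set of paths with a given first edge has a \emph{rightmost} element.

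Fix $h\in\calH_0$ with both connections. Choose edges $e^\pm$ at $x$ such that some path in $\xi^\pm$ starts with $e^\pm$, and let $P^\pm$ be the rightmost such path.

By~\eqref{eq:super} and the degree bound, $P^+$ and $P^-$ meet only at the terminals. They therefore form a Jordan curve. Let $\Omega^\pm$ be the complementary open disc lying to the right of $P^\pm$. Partition the edges into
\[
E^+:=\{\text{edges in }\Omega^+\}\cup\{\text{edges of }P^-\},\qquad
E^-:=\{\text{edges in }\Omega^-\}\cup\{\text{edges of }P^+\}.
\]

Let $V^\circ$ be the set of non-terminal vertices. Let $D^\pm\subseteq V^\circ$ consist of $P^\pm\cap V^\circ$ and of all vertices that can be reached from it along edges of $\xi^\pm$ lying in $\Omega^\pm$, without visiting a terminal. Then $\pm h\ge0$ on $D^\pm$.

A vertex of $P^+\cap V^\circ$ has at most one edge off $P^+$. Consequently,
\begin{equation}\label{eq:touch}
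u\in P^+\cap D^-\quad\Longrightarrow\quad h(u)=0,\ \text{and $u$ has a third edge, which lies in }\Omega^-.
\end{equation}
The same holds with the signs exchanged.

On $V^\circ$, let $\sigma^\pm$ equal $1$ on $D^\pm$ and $-1$ elsewhere, and set
\[
g^\pm:=\sigma^\pm\cdot(\tfrac12\pm h).
\]
Define a form $\eta$ on the edges of $E^\pm$ by
\begin{equation}\label{eq:eta}
\begin{aligned}
\eta(u\to v)&:=g^\pm(v)-g^\pm(u)&&\text{if }u,v\in V^\circ,\\
\eta(t\to v)&:=\pm\sigma^\pm(v)\,h(v)&&\text{if }t\in\{x,y\}.
\end{aligned}
\end{equation}
Replacing $(h,e^+,e^-)$ by $(-h,e^-,e^+)$ exchanges all superscripts and leaves $\eta$ unchanged. We refer to this as the \emph{symmetry} of the construction.

\begin{lemma}\label{lem:valid}
The form $\eta$ belongs to $\calV$.
\end{lemma}

\begin{proof}
We first check the Lipschitz condition. By symmetry, consider an edge of $E^+$. We have $\eta=\pm\nabla h$ on it, unless it joins some $u\in D^+$ to some $v\in V^\circ\setminus D^+$. Such an edge is not in $\xi^+$: this follows from the definition of $D^+$ if it lies in $\Omega^+$, and from~\eqref{eq:super} if it lies on $P^-$. There $|\eta|=|h(u)+h(v)+1|$, so~\eqref{eq:parity} and~\eqref{eq:reflect} apply.

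We now compute the curl. On $V^\circ$, let $g:=g^+$ on $\Omega^+\cup P^-$ and $g:=g^-$ on $\Omega^-\cup P^+$. Put $g(x)=g(y)=\frac12$. If $u\in P^\pm\cap V^\circ$ has an edge in $\Omega^\pm$, then $u\notin D^\mp$ by~\eqref{eq:touch}. Therefore
\[
g^\pm(u)=\tfrac12\pm h(u)=g^\mp(u)+1=g(u)+1.
\]
Let $\gamma^\pm$ be a curve running just to the right of $P^\pm$, from a face incident to $x$ to a face incident to $y$. Let $\chi^\pm$ be the form that counts signed crossings of $\gamma^\pm$ from left to right. Then
\[
\eta=\nabla g-\chi^+-\chi^-+\zeta,
\]
where $\zeta$ is supported on the edges at the terminals, and $\zeta(t\to v)=\frac12(1-\sigma^\pm(v))\in\{0,1\}$ on $E^\pm$.

The curl of $\chi^++\chi^-$ consists of two equal unit charges on faces incident to $x$, and two opposite ones on faces incident to $y$. The curl of $\zeta$ is supported on faces incident to a terminal. It sums to zero over the faces incident to each terminal, and has $\ell^1$-norm at most $2d$. Hence $\curl\eta\in\calQ$.
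\end{proof}

\subsection{Recovering the height function}

\begin{lemma}\label{lem:recover}
The triple $(\eta,e^+,e^-)$ determines $h$.
\end{lemma}

\begin{proof}
For a path $P$, let $H$ be the function on $P$ obtained by summing $\eta$ along $P$, starting from $H(x)=0$. Call $P$ \emph{$\eta$-open} if $H(u)+H(v)\ge K_{uv}$ on each of its edges. We claim that $P^+$ is the rightmost $\eta$-open path starting with $e^+$.

First, $P^+$ is $\eta$-open. Its edges lie in $E^-$. Its first and last non-terminal vertices have degree two, so they are not in $D^-$. Hence $H=g^-+\frac12$ on $P^+\cap V^\circ$, and $H(y)=0$. By~\eqref{eq:touch}, $H=h$ on $P^+$, except on $D^-$, where $H=1$ and $h=0$. Thus $H\ge h$ along a path of $\xi^+$.

Now suppose that an $\eta$-open path $P$ follows $P^+$ up to a vertex $u$, and then leaves it to the right, through an edge in $\Omega^+$. By~\eqref{eq:touch}, $H(u)=h(u)$. Consider a step $v\to v'$ of $P$, where $v=u$ or $v\in D^+\setminus P^+$, and assume that $H(v)=h(v)$. This edge belongs to $E^+$, so
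\begin{equation}\label{eq:step}
H(v')=\begin{cases}h(v')&\text{if }v'\in D^+\cup\{y\},\\-1-h(v')&\text{if }v'\in V^\circ\setminus D^+.\end{cases}
\end{equation}
In the second case, $H(v)+H(v')=h(v)-h(v')-1<K_{vv'}$, which is impossible since $P$ is $\eta$-open. In the first case, the edge belongs to $\xi^+$.

By induction, $P$ uses only edges of $\xi^+$ until it next meets $P^+$, possibly at $y$. As $P$ is self-avoiding, it meets $P^+$ after $u$. Continuing along $P^+$ from there gives a path in $\xi^+$ that starts with $e^+$ and lies to the right of $P^+$. This contradiction proves the claim.

By symmetry, $P^-$ is the rightmost $\eta$-open path starting with $e^-$. We have thus recovered $P^\pm$, and with them $\Omega^\pm$ and $E^\pm$.

The computation~\eqref{eq:step} also recovers $D^+$. Start from the vertices of $P^+\cap V^\circ$ that have an edge in $\Omega^+$, where $H=h$. Sum $\eta$ along edges in $\Omega^+$, avoiding the terminals, and cross an edge only if $H(v)+H(v')\ge K_{vv'}$. The vertices reached, together with $P^+\cap V^\circ$, form $D^+$. We recover $D^-$ in the same way.

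Once $\sigma^\pm$ are known, \eqref{eq:eta} determines the height at one end of any edge from the height at the other end. Since $h(x)=0$, this determines $h$.
\end{proof}

There are at most $d^2$ pairs $(e^+,e^-)$. Proposition~\ref{prop:count} therefore follows from Lemmata~\ref{lem:arms}, \ref{lem:valid}, and~\ref{lem:recover}.

\section{Stiffening a planar network}\label{sec:stiff}

In this section, $N$ is a finite network embedded in the sphere, with terminals $x$ and $y$. It carries either the \emph{Gaussian weights} $w_e(k)=e^{-c_ek^2/2}$ or the \emph{Bessel weights} $w_e(k)=I_k(1/c_e)$. The \emph{energy} of a form $f$ is $\sum_ef_e^2/c_e$.

\begin{definition}
A \emph{stiffening} of $N$ is a network obtained by finitely many of the following operations.
\begin{enumerate}
\item Replace an edge by two edges in series with the same total resistance.
\item Add an edge inside a face.
\item Identify two non-terminal vertices across a face incident to both.
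\end{enumerate}
\end{definition}

Each face of a stiffening lies in a face of $N$.

\subsection{Monotonicity}

For a discrete subset $S$ of a Euclidean space, write $\rho(S):=\sum_{z\in S}e^{-|z|^2/2}$. For a lattice $L$ of any rank, let $X_L$ have law proportional to $e^{-|z|^2/2}$ on $L$. The first part of the next lemma is due to Regev and Stephens-Davidowitz~\cite{RSD17}. We recall its short proof.

\begin{lemma}\label{lem:rsd}
If $M\subseteq L$ are lattices, then $\E\langle u,X_M\rangle^2\le\E\langle u,X_L\rangle^2\le|u|^2$ for every vector $u$. Moreover,
\begin{equation}\label{eq:shift}
\rho(L+u)\le e^{-\operatorname{dist}(u,\operatorname{span}L)^2/2}\rho(L).
\end{equation}
\end{lemma}

\begin{proof}
For $a\in M/2M$, let $F_a(u):=\sum_{z\in2M+a+u}e^{-|z|^2/4}$. Passing to sums and differences gives
\[
\rho(M+u)\rho(M+v)=\sum_aF_a(u+v)F_a(u-v).
\]
In particular, $\rho(M)\rho(M+u)=\sum_aF_a(u)^2$. Hence
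\[
2\rho(M+u)\rho(M+v)\le\rho(M)\big(\rho(M+u+v)+\rho(M+u-v)\big).
\]
Summing over $v\in L/M$ yields $\rho(M+u)/\rho(M)\le\rho(L+u)/\rho(L)$.

Poisson summation gives $\rho(L+u)\le\rho(L)$ for $u\in\operatorname{span}L$, and~\eqref{eq:shift} follows by orthogonal decomposition. Finally, $\E e^{\langle u,X_L\rangle}=e^{|u|^2/2}\rho(L+u)/\rho(L)$. Expanding to second order in $u$ gives the variance bounds.
\end{proof}

We apply this to the lattice of vectors $(\sqrt{c_e}\,\nabla_eh)_e$. Conditioning heights to be equal amounts to passing to a sublattice.

\begin{lemma}\label{lem:gauss}
For Gaussian weights, stiffening does not increase $\Var[h(y)]$.
\end{lemma}

\begin{proof}
The third operation passes to a sublattice. The second passes to a sublattice of $L\oplus\sqrt c\,\Z$, where $c$ is the new conductance. For the first, allow the new vertex to take values in $\frac1j\Z$. This enlarges the lattice, and the law of the old heights converges to the original one as $j\to\infty$.
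\end{proof}

For Bessel weights, we use the expansion $e^{r\cos\phi}=\sum_kI_k(r)e^{ik\phi}$. It shows that
\begin{equation}\label{eq:duality}
Z(q)/Z(0)=\langle\cos(q\cdot\theta)\rangle,
\end{equation}
where the right-hand side refers to the XY model on the dual graph of $N$, with couplings $1/c_e$.

\begin{lemma}\label{lem:bessel}
For Bessel weights, the following hold.
\begin{enumerate}
\item Let $q'$ be an integer function on the faces of a stiffening, and let $q$ be obtained by summing $q'$ over each face of $N$. Then the ratio~\eqref{eq:duality} for $q'$ in the stiffening is at most the ratio for $q$ in $N$.
\item The variance of $h(y)$ is at most the energy of any unit flow from $x$ to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the dual graph, the first operation splits a coupling into two parallel couplings, which changes nothing. The other two split a vertex into two vertices, joined by a finite or zero coupling. Sending that coupling to infinity undoes the operation, so the first part follows from Ginibre's inequality.

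The second part is known from~\cite{EL23b}. For any real form $f$, duality and Jensen's inequality give
\[
\E\,e^{i\sum_ef_e\nabla_eh}
=\Big\langle e^{\sum_e(\cos(\nabla_e\theta+f_e)-\cos\nabla_e\theta)/c_e}\Big\rangle
\ge e^{-\sum_ef_e^2/(2c_e)}.
\]
Take $f$ to be a small multiple of the flow, and expand to second order.
\end{proof}

\subsection{Reduction to an admissible graph}

A \emph{bundle} is a set of parallel edges with two-sided faces between consecutive members. A form with no curl on these faces is constant on the bundle. We may therefore treat the bundle as one edge whose weight is the product of the weights. Its conductance is defined as the sum of the conductances.

For both families of weights, a bundle of conductance $c$ has a weight that is nonincreasing on $\Z_{\ge0}$ and satisfies
\[
\log\frac{w(k)}{w(0)}=-\frac{ck^2}2+O(c^2)\qquad(k=1,2),
\]
uniformly in the bundle as $c\to0$. For Bessel weights this follows from the expansion
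\[
I_k(r)=\frac{e^r}{\sqrt{2\pi r}}\Big(1-\frac{4k^2-1}{8r}+O(r^{-2})\Big).
\]
Thus $2w(1)-w(0)-w(2)=w(0)(c+O(c^2))$. We fix $\eps>0$ so that every bundle of conductance at most $112\eps$ is flat. We prove Theorems~\ref{thm:dg} and~\ref{thm:xy} with $\kappa:=\eps/4$.

\begin{definition}
A \emph{curve system} consists of $n\ge1$ simple curves that avoid the non-terminal vertices and cross the edges transversally, finitely many times. It is of one of two types.
\begin{itemize}
\item \emph{Circular}: the curves are closed and disjoint, and each separates $x$ from $y$.
\item \emph{Radial}: the curves run from $x$ to $y$ and are otherwise disjoint, and no face of $N$ is incident to both terminals.
\end{itemize}
Let $n\alpha_e$ be the total number of crossings of the edge $e$. The \emph{cost} of the system is $\calA:=\sum_ec_e\alpha_e^2$.
\end{definition}

\begin{proposition}\label{prop:stiff}
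Suppose that $c_e\le\eps$ for every edge of $N$, and that $\pi(v)\le\eps$ for every non-terminal vertex. Given a curve system of cost $\calA$, there is a stiffening $N'$ with the following properties.
\begin{enumerate}
\item After suitable bundles are treated as single edges, $N'$ is admissible and has flat weights.
\item In the circular case, the terminals keep their degrees. In the radial case, their degrees are bounded in terms of the faces of $N$ incident to them and the conductances on those faces.
\item The network $N'$ carries a flow $f$ of energy at most $2\calA/\eps^2$. In the radial case, $f$ is a unit flow from $x$ to $y$. In the circular case, $f$ is an average of closed walks that avoid the terminals and wind once around $x$ relative to $y$, all in the same direction.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: adding edges along the curves.}
Put $\ell_e:=\lceil\eps/c_e\rceil\le2\eps/c_e$. Subdivide each edge $e$ by $\ell_e$ \emph{nodes}, placed at the fractions $\frac13+\frac j{3\ell_e}$ of its resistance for $1\le j\le\ell_e$. The two end pieces have conductance at most $3c_e$, and the other pieces at most $6\eps$.

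Replace each curve by the same number of nearby parallel copies, chosen so that every $N_e:=n\alpha_e/\ell_e$ becomes an integer. This does not change $\alpha_e$. Slide the crossings of $e$ along $e$, in order, so that exactly $N_e$ of them pass through each node. The nodes cut the curves into noncrossing arcs. Discard arcs that begin and end on the same side of the same node.

Add the remaining arcs as edges. An arc between nodes on $e$ and $e'$ receives conductance $\eps/\max(N_e,N_{e'})$. An arc between a terminal and a node on $e$ receives conductance $\eps/N_e$. Each node is the endpoint of at most $2N_e$ arcs, so now $\pi(v)\le14\eps$ at every non-terminal vertex.

Let $f$ send a current $1/n$ along each curve. Its energy is at most
\[
\sum_e\ell_e\cdot2N_e\cdot\frac{N_e}{\eps n^2}
=\frac2\eps\sum_e\frac{\alpha_e^2}{\ell_e}\le\frac{2\calA}{\eps^2}.
\]

In the radial case, we make one change. Where several arcs join the same corner at a terminal to the same side of the same node, we add a single edge with their total conductance instead. This conductance is at most $\eps$, and the energy is unchanged. The second property follows. In the circular case, the added cycles ensure that no face is incident to both terminals.

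\emph{Step 2: reducing the degrees.}
Subdivide every edge at the midpoint of its resistance. Let $v$ be a non-terminal vertex present at the end of Step~1. List its half-edges in cyclic order, and let $c_1,c_2,\dots$ be the conductances of the corresponding full edges. Put
\[
t_i:=c_1+\dots+c_{i-1}+c_i/2\in[0,\pi(v)).
\]
We use the dyadic subintervals of $[0,\pi(v))$, as in the alphabetic code of Gilbert and Moore~\cite{GM59}. If an interval $I$ of generation $k$ contains at least two of the points $t_i$, then
\begin{equation}\label{eq:dyadic}
\sum_{i:\,t_i\in I}c_i\le2\cdot2^{-k}\pi(v),
\end{equation}
because the extreme points in $I$ are separated by at least half of this sum.

Starting from $v$, cut half-edge $i$ into successive pieces of resistance $2^{-k}/(4c_i)$, for $k=1,2,\dots$. Continue as long as the interval of generation $k$ containing $t_i$ contains another of the points. The remainder of the half-edge has conductance at most $4c_i$.

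For each interval $I$ of generation $k\ge1$ containing at least two points, identify the $k$-th subdivision points of the half-edges with $t_i\in I$. These half-edges are consecutive, so this is a stiffening. Their $k$-th pieces form a bundle, whose conductance is at most $8\pi(v)\le112\eps$ by~\eqref{eq:dyadic}.

The vertex associated with $I$ has one bundle towards $v$, and at most one further edge or bundle for each half of $I$. The vertex $v$ itself has at most two. The neighbours of the terminals are midpoints, which have degree two. Hence the resulting graph is admissible, with flat weights. Each piece of an edge carries the same current as the edge did, so $f$ keeps its energy and its other properties.
\end{proof}

\subsection{Doubling}

Let $G$ be an infinite planar network. A \emph{domain} is a finite connected set of vertices $\Lambda$ such that all other vertices lie in the unbounded face of the subgraph induced by $\Lambda$. Every finite set is contained in a domain: enlarge it to a connected set, and add all vertices in its bounded faces.

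Draw a Jordan curve closely around this subgraph, crossing each edge that leaves $\Lambda$ exactly once. The \emph{double} of $\Lambda$ is the network on the sphere obtained by gluing the enclosed disc to its mirror image. The crossing points become vertices of degree two, called \emph{mirror vertices}. Both edges at a mirror vertex receive the conductance of the original edge.

\section{Delocalisation of the discrete Gaussian model}\label{sec:dg}

For finite sets $A\subseteq\Lambda$, let $V(A,\Lambda)$ be the variance of the height on $A$ under $\mu_\Lambda$, conditioned on $h$ being constant on $A$.

\begin{lemma}\label{lem:annulus}
Let $G$ be as in Theorem~\ref{thm:dg} and recurrent. For every finite connected set $A$, we have $V(A,\Lambda)>\frac14$ for all sufficiently large domains $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda$ contain $A$ and its neighbours. In the double of $\Lambda$, contract $A$ to a terminal $x$ and its mirror image to a terminal $y$. Delete the resulting loops, and multiply all conductances by two. Call this network $N$, and give it Gaussian weights. It satisfies the hypotheses of Proposition~\ref{prop:stiff}. The quantity $d=\deg x+\deg y$ depends only on $A$.

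\emph{Step 1: comparison with zero boundary conditions.}
A height function on $N$ is a pair $(h_1,h_2)$ of functions on one half that agree at the mirror vertices. We have
\[
\sum_e2c_e\big((\nabla_eh_1)^2+(\nabla_eh_2)^2\big)
=\sum_ec_e\big(\nabla_e(h_1+h_2)\big)^2+\sum_ec_e\big(\nabla_e(h_1-h_2)\big)^2.
\]
The difference $h_1-h_2$ vanishes at the mirror vertices. The lattice of $N$ is thus a sublattice of an orthogonal sum, whose second summand is the lattice defining $V(A,\Lambda)$. Lemma~\ref{lem:rsd} gives
\begin{equation}\label{eq:double}
\Var_N[h(y)]\le V(A,\Lambda).
\end{equation}

\emph{Step 2: a cheap circular system.}
Let $R$ be the effective resistance in $G$ between $A$ and the complement of $\Lambda$. By mirror symmetry, it is also the resistance between $x$ and $y$ in $N$. Let $\phi$ be the potential on $N$ with $\phi(x)=0$ and $\phi(y)=1$, so that $\sum_ec_e(\nabla_e\phi)^2=1/R$ in $N$.

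Extend $\phi$ linearly along the edges, and piecewise linearly over the faces. For generic $t\in(0,1)$, the level set $\{\phi=t\}$ contains a simple closed curve separating $x$ from $y$. Choose one such curve for a generic $t$ in each interval $(\frac{i-1}n,\frac in)$. Then $\alpha_e\le|\nabla_e\phi|+2/n$. For large $n$, this circular system has cost at most $2/R$.

\emph{Step 3: vortices are expensive.}
Let $N'$ and $f$ be given by Proposition~\ref{prop:stiff}. The energy of $f$ is at most $4/(\eps^2R)$.

Fix $q\in\calQ$. The vectors $(\sqrt{c_e}\,\eta_e)_e$ with $\curl\eta=q$ form a coset of the lattice of gradients. The vector $(f_e/\sqrt{c_e})_e$ is orthogonal to that lattice. Its inner product with each element of the coset is $\sum_ef_e\eta_e=\pm2$, by the definition of $\calQ$. The squared distance from the coset to the span of the lattice is therefore at least $\eps^2R$. By~\eqref{eq:shift},
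\[
Z(q)/Z(0)\le e^{-\eps^2R/2}\qquad\text{in }N'.
\]

Suppose now that $V(A,\Lambda)\le\frac14$. By~\eqref{eq:double} and Lemma~\ref{lem:gauss}, the integer $h(y)$ has variance at most $\frac14$ in $N'$. Hence $\P(h(y)=0)\ge\frac34$, and Theorem~\ref{thm:vortex} gives
\[
\frac1{2d^2}\le(4d+9)^d\,e^{-\eps^2R/2}.
\]
This fails for large $\Lambda$, since $d$ is fixed and $R\to\infty$ by recurrence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dg}]
By Lemma~\ref{lem:rsd}, $\Var_{\mu_\Lambda}[h(o)]$ is nondecreasing in $\Lambda$. It is also at most the energy of any unit flow from $o$ to the complement of $\Lambda$. Hence it is bounded if $G$ is transient.

Let $G$ be recurrent. By Lemma~\ref{lem:annulus}, we can choose
\[
\{o\}=A_1\subseteq\Lambda_1\subseteq A_2\subseteq\Lambda_2\subseteq\cdots
\]
so that $V(A_i,\Lambda_i)>\frac14$, and so that $A_{i+1}$ is connected and contains all neighbours of $\Lambda_i$.

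Condition $\mu_{\Lambda_n}$ on $h$ being constant on $A_{i+1}\setminus\Lambda_i$ for each $i<n$. This does not increase the variance of $h(o)$. Under the conditioned measure, $h(o)$ is a sum of $n$ independent increments, with variances $V(A_i,\Lambda_i)$. Therefore $\Var_{\mu_{\Lambda_n}}[h(o)]>n/4$.
\end{proof}

\section{Long-range order in the XY model}\label{sec:xy}

\begin{lemma}\label{lem:charge}
Let $G$ be as in Theorem~\ref{thm:xy} and transient. There exist a finite set of vertices $B$ and a constant $a>0$ with the following property. For arbitrarily large finite sets $\Lambda$, some integer vector $q$ supported on $B$ satisfies $\sum_vq_v=2$ and $\langle\cos(q\cdot\theta)\rangle_\Lambda\ge a$.
\end{lemma}

\begin{proof}
\emph{Step 1: the terminals.}
By transience, there is a unit flow $\vartheta$ from a vertex $o$ to infinity with $\sum_e\vartheta_e^2/J_e<\infty$. Put $\delta:=\eps^2/24$. Choose a finite set $B_0\ni o$ such that the edges not contained in $B_0$ contribute at most $\delta$ to this sum.

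Take a finite tree in the dual graph that contains a face incident to each vertex of $B_0$. Delete the edges of $G$ that it crosses. The resulting network $G'$ is connected, and the faces in the tree have merged into one bounded face $x$. Let $B\supseteq B_0$ be the set of vertices on $x$. Every deleted edge has both ends in $B$.

Let $\Lambda$ be a domain of $G'$ containing $B$ and its neighbours, and let $\widehat G$ be its double. Write $y$ and $\bar B$ for the mirror images of $x$ and $B$. Let $N$ be the dual of $\widehat G$, with terminals $x$ and $y$, conductances $c_e=1/J_e$, and Bessel weights.

Every face of $\widehat G$ other than $x$ and $y$ is either a copy of a face of $G$, or the union of two mirror copies of part of one. So $N$ satisfies the hypotheses of Proposition~\ref{prop:stiff}. Its faces at the terminals correspond to the vertices of $B$ and $\bar B$. They do not depend on $\Lambda$, and none is incident to both terminals.

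\emph{Step 2: a cheap radial system.}
Restrict $\vartheta$ to the edges that meet $\Lambda$ and are not contained in $B$, and continue it by reflection. This gives a unit flow from $B$ to $\bar B$ in $\widehat G$, of energy at most $2\delta$. Approximate it by a rational such flow of energy at most $3\delta$, and multiply by an integer $n$ that clears the denominators.

Draw each unit of flow as a directed strand along its edge. Balance the vertices of $B$ and $\bar B$ by strands to or from the points $x$ and $y$. At each vertex, pair incoming with outgoing strands without crossings, by repeatedly joining two adjacent strands of opposite direction. Since the net flux is $n$, at least $n$ of the resulting curves run from $x$ to $y$. Keeping $n$ of them gives a radial system for $N$ of cost at most $3\delta$.

\emph{Step 3: vortices are cheap.}
Let $N'$ be given by Proposition~\ref{prop:stiff}. Its parameter $d$ is bounded independently of $\Lambda$. By Lemma~\ref{lem:bessel},
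\[
\Var_{N'}[h(y)]\le6\delta/\eps^2=\tfrac14.
\]
Theorem~\ref{thm:vortex} now gives some $q'\in\calQ$ with $Z(q')/Z(0)\ge a$ in $N'$, where $a>0$ does not depend on $\Lambda$.

By Lemma~\ref{lem:bessel} and~\eqref{eq:duality}, the XY model on $\widehat G$ satisfies
\[
\langle\cos(q\cdot\theta+\bar q\cdot\theta)\rangle\ge a
\]
for some $q$ supported on $B$ and $\bar q$ supported on $\bar B$. After a change of sign, we may assume that $\sum q=2$ and $\sum\bar q=-2$.

Identify all mirror vertices and restore the deleted edges. By Ginibre's inequality, the correlation does not decrease. By rotation invariance, we may fix the angle at the identified vertex to be zero. The two halves are then independent, each with law $\langle\,\cdot\,\rangle_\Lambda$, and this law is invariant under $\theta\mapsto-\theta$. The correlation therefore factorises, and it is at most $\langle\cos(q\cdot\theta)\rangle_\Lambda$.
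\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xy}]
If $G$ is recurrent, then $m\equiv0$ by the Mermin--Wagner theorem for recurrent networks~\cite{MW94}. Let $G$ be transient, and take $B$, $a$, $\Lambda$, and $q$ as in Lemma~\ref{lem:charge}.

Put $s_v:=\cos(\theta_v+\frac\pi4)$ and $s_v':=\sin(\theta_v+\frac\pi4)$. Conditionally on $|s|$ and $s'$, the signs of $s$ form a ferromagnetic Ising model with couplings $J_{uv}|s_us_v|$ and plus boundary conditions. Consider its Edwards--Sokal coupling, and write $v\leftrightarrow\Lambda^c$ for connection to the boundary.

If no vertex of $B$ is connected to the boundary, flip all clusters that meet $B$. This preserves the law and acts on $B$ as $\theta\mapsto\frac\pi2-\theta$. Since $\sum q=2$, it changes the sign of $\cos(q\cdot\theta)$. Hence
\begin{equation}\label{eq:connect}
a\le\langle\cos(q\cdot\theta)\rangle_\Lambda\le\sum_{v\in B}\P(v\leftrightarrow\Lambda^c).
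\end{equation}

In the same coupling,
\[
\E\big[|s_v|\,\mathbf 1_{\{v\leftrightarrow\Lambda^c\}}\big]=\langle s_v\rangle_\Lambda=\langle\cos\theta_v\rangle_\Lambda/\sqrt2.
\]
The density of $\theta_v$ is bounded in terms of the couplings at $v$ alone, so $\P(|s_v|\le t)\le C_vt$. Thus, for every $t>0$,
\[
\P(v\leftrightarrow\Lambda^c)\le C_vt+\langle\cos\theta_v\rangle_\Lambda/t.
\]
If $m$ vanished on $B$, then letting $\Lambda\nearrow G$ and then $t\to0$ would contradict~\eqref{eq:connect}.
\end{proof}

\end{document}
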